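\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Absolute continuity of Riesz pseudo-balayage]{Absolute continuity of Riesz pseudo-balayage and the threshold for dimension reduction in minimum energy problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Riesz kernel $|x-y|^{\alpha-n}$ of order $\alpha>2$ on $\R^n$ the maximum principle fails, and a measure of minimum energy in a smooth external field may be singular. We prove that this dimension reduction is possible only for $\alpha>3$. If $2<\alpha\le3$, then, in the interior of the conductor and for any external field of class $C^4$, the inner pseudo-balayage and the weighted equilibrium measure have densities in $L^{1/(\alpha-2)}_{\rm loc}$ and give no mass to the boundaries of their supports. No symmetry or convexity is assumed, and both the bound $\alpha\le3$ and the exponent are sharp. The theorem holds on submanifolds and for more general kernels. Consequently, the capacitary measure of a smooth body has a density with respect to surface measure when $3<\alpha\le4$, which is false for $\alpha>4$, and local minimizers of the attractive-repulsive energy with kernel $|x|^a/a-|x|^b/b$ are absolutely continuous when $2-n<b\le3-n$. For larger orders we show that the support has integer dimension near every nondegenerate point. The maximum principle is replaced by the fact that the square root of the weighted potential, normalized to vanish on the support, is subharmonic up to a bounded error.
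\end{abstract}

\subjclass[2020]{Primary 31C15; Secondary 31B15, 35R35}
\keywords{Minimum Riesz energy problems with external fields, inner pseudo-balayage, dimension reduction, higher order obstacle problems}

\maketitle

\section{Dimension reduction: a motivation and a model case}\label{sec-intr}

We study minimum energy problems for the Riesz kernels $\kappa_\alpha(x,y):=|x-y|^{\alpha-n}$ on $\R^n$ in the range $2<\alpha<n$, where neither the maximum principle nor balayage is available. Zorii \cite{Z} showed that the role of balayage can be taken over by the inner pseudo-balayage. She used it to decide when the Gauss variational problem is solvable, to give conditions for the solution to have compact support, and to find that support in some examples. Our goal is to determine what kind of measures these minimizers are.

For $\alpha\le2$ the potential of a minimizer solves an obstacle problem with a comparison principle, and a smooth external field produces an absolutely continuous measure in the interior of the conductor; see \cite{CDM,Si,Wa}. For larger $\alpha$ the minimizer can live on a sphere even when the conductor is the whole space. This is the \emph{dimension reduction} of Chafa\"{\i}, Saff and Womersley \cite{CSW1,CSW2}, who asked when it occurs; see also \cite{CMSVW}. The same question arises for attractive-repulsive energies. There Balagu\'e, Carrillo, Laurent and Raoul \cite{BCLR} proved that every part of a minimizer has dimension at least $n+2-\alpha$, and they reported that non-integer dimensions never appeared in their computations (cf.\ the open problems in \cite{CFP}).

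The bound of \cite{BCLR} excludes hypersurfaces for $\alpha<3$, but it allows singular measures of every dimension between $n+2-\alpha$ and $n$. We show that none of them occurs: \emph{for smooth external fields, dimension reduction is possible if and only if $\alpha>3$.} The results are formulated in Section~\ref{sec-res} and proved in Sections~\ref{sec-prel}--\ref{sec-sharp}. They are compared with earlier ones in Section~\ref{sec-comp}.

\subsection{A model case}
Let $2<\alpha<\min\{4,n\}$, and let $\mu$ be the equilibrium measure on $\R^n$ in a smooth external field $f$. After a constant is added to $f$, the weighted potential $v:=U^\mu+f$ is nonnegative and vanishes on the support $S(\mu)$. Off the support,
\begin{equation}\label{model}
\Delta^2v(x)=\Delta^2f(x)-c_{n,\alpha}\int|x-y|^{\alpha-n-4}\,d\mu(y),
\end{equation}
where $c_{n,\alpha}=(n-\alpha)(n-\alpha+2)(\alpha-2)(4-\alpha)>0$. The integral is infinite at $\mu$-almost every point, so $\Delta^2v<0$ in the holes of the support near such a point.

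On the line this sign rules out small holes: a function with negative fourth derivative on an interval, vanishing together with its derivative at both ends, is negative. Carrillo and Shu \cite{CS} used the sign of the fourth derivative to treat one-dimensional minimizers. In higher dimensions the bi-Laplacian has no such comparison principle, and the holes need not be separated from one another.

We prove instead that $\Delta\sqrt v$ is bounded from below. Up to harmless errors, $\sqrt v$ is thus subharmonic, while $\Delta v$ is positive and superharmonic where $v>0$. Green's formula for $\sqrt v$ and $\sqrt{\Delta v}$ then bounds the integral of $\sqrt{v/\Delta v}$ against the last term in (\ref{model}). The weight $\sqrt{v/\Delta v}$ behaves like a length. For $\alpha\le3$ the resulting estimate implies that, around $\mu$-almost every point, the support has holes at only finitely many scales.

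Throughout, $C$ and $c$ denote finite positive constants which may change from line to line, and $\mathcal H^t$ is the $t$-dimensional Hausdorff measure.

\section{On the inner pseudo-balayage and the Gauss variational problem}

We recall the facts from \cite{Z} that we need. Let $U^\mu:=\int\kappa_\alpha(\cdot,y)\,d\mu(y)$, and let $\mathcal E^+(A)$ be the cone of positive measures of finite energy concentrated on $A\subset\R^n$. A property holds \emph{nearly everywhere} (n.e.) if it fails only on a set of inner capacity zero. Given an external field $f$, the \emph{Gauss functional} is
\[
I_f(\mu):=\int U^\mu\,d\mu+2\int f\,d\mu .
\]
For $f=-U^\omega$, $\omega$ being a signed measure, its minimizer over $\mathcal E^+(A)$ is the \emph{inner pseudo-balayage} $\hat\omega^A$. Its minimizer over the probability measures in $\mathcal E^+(A)$ is the \emph{weighted equilibrium measure} $\lambda_{A,f}$. Both are described by the conditions
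\begin{equation}\label{frost}
U^\mu+f\ge\ell\quad\text{n.e.\ on $A$},\qquad U^\mu+f\le\ell\quad\text{$\mu$-a.e.}
\end{equation}

\begin{theorem}[{\cite[Theorems~3.5, 5.4]{Z}}]\label{th-Z}
Let $A$ have positive inner capacity, and let $\mathcal E^+(A)$ be closed in the energy norm, as it is for closed $A$. Let $\omega$ either have finite energy or be compactly supported in $\R^n\setminus\overline A$, and put $f:=-U^\omega$. Then $\hat\omega^A$ exists, and it is the only $\mu\in\mathcal E^+(A)$ satisfying {\rm(\ref{frost})} with $\ell=0$. If $\lambda_{A,f}$ exists, it satisfies {\rm(\ref{frost})} with some $\ell\in\R$.
\end{theorem}

Conditions (\ref{frost}) also hold for equilibrium measures in continuous confining fields and, with $f=0$ and $\ell=1$, they characterize the capacitary measure $\gamma_A$ of a compact set $A$; see \cite{BHS,L}. We shall use no other property of these measures.

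\section{On the structure of minimizers}\label{sec-res}

Our results are local, and they depend only on the leading singularity of the kernel. We work under the following permanent assumptions.

\begin{itemize}
\item[$(\mathcal P_1)$] The kernel is $\kappa(x,y)=W(|x-y|)$, where $W\in C^\infty(0,\infty)$, $W(0):=W(0+)$, and, for some $s>-2$ and $\delta>0$,
\[
\Bigl|\frac{d^j}{dr^j}\bigl(W'(r)+r^{-s-1}\bigr)\Bigr|\le C_j\,r^{-s-1+\delta-j}\qquad(0<r\le1,\ j=0,1,\dots).
\]
\item[$(\mathcal P_2)$] $M\subset\R^n$ is a bounded embedded $C^\infty$ submanifold without boundary, not necessarily closed, of dimension $k\ge2$, and
\[
\beta:=k-2-s>0 .
\]
\item[$(\mathcal P_3)$] $\mu$ is a finite positive measure on $M$, $f\in C^4(M)$, and the function $v:=\int\kappa(\cdot,y)\,d\mu(y)+f$ satisfies
\[
v\ge0\quad\text{$\mathcal H^k$-a.e.\ on $M$},\qquad v\le0\quad\text{$\mu$-a.e.}
\]
\end{itemize}
Up to a positive factor, $(\mathcal P_1)$ holds for $\kappa_\alpha$ with $s=n-\alpha$, and for the logarithmic kernel with $s=0$. The main case of $(\mathcal P_2)$ is that of an open set $M\subset\R^n$; for $\kappa_\alpha$ we then have $\beta=\alpha-2$. We denote by $S$ the support of $\mu$ in $M$, and by $S^\circ$ and $\partial S$ its interior and boundary relative to $M$.

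\subsection{On the absolute continuity}
The main result of the paper is the following.

\begin{theorem}\label{th-main}
Let $\beta\le1$, that is, $k-3\le s<k-2$. Then:
\begin{itemize}
\item[\rm(a)] $\mu(\partial S)=0$. In particular, $S$ is the closure of its interior in $M$.
\item[\rm(b)] $\mu=\rho\,\mathcal H^k|_M$ with $\rho\in L^{1/\beta}_{\rm loc}(M)$.
\item[\rm(c)] On $S^\circ$, the measure $\mu$ has a continuous density, which is of class $C^\infty$ if $f$ is.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor-riesz}
Let $2<\alpha\le3$, $\alpha<n$, and let $\mu\in\mathcal E^+(A)$ satisfy {\rm(\ref{frost})}; for instance, $\mu=\hat\omega^A$ or $\mu=\lambda_{A,f}$. Let $D\subset A$ be open and $f\in C^4(D)$. Then $\mu|_D$ has a density in $L^{1/(\alpha-2)}_{\rm loc}(D)$, and it is concentrated on the interior of $S(\mu)$.
\end{corollary}

In $\R^3$ this covers every Riesz kernel for which the maximum principle fails. On manifolds of lower dimension, Theorem~\ref{th-main} applies to larger orders.

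\begin{corollary}\label{cor-cap}
Let $3<\alpha\le4$, $\alpha<n$, and let $A$ be the closure of a bounded domain with $C^\infty$ boundary. Then $\gamma_A=\rho\,\mathcal H^{n-1}|_{\partial A}$ with $\rho\in L^{1/(\alpha-3)}(\partial A)$, and $\rho$ is of class $C^\infty$ on a relatively open subset of $\partial A$ which carries $\gamma_A$.
\end{corollary}

In the next statement $r^0/0$ means $\log r$, and local minimality refers to the $\infty$-Wasserstein distance, as in \cite{BCLR}.

\begin{corollary}\label{cor-int}
Let $n\ge2$, $2-n<b\le3-n$, $a>b$, and $W(r)=r^a/a-r^b/b$. Let $\mu$ be a compactly supported probability measure on $\R^n$ at which $\iint W(|x-y|)\,d\mu\,d\mu$ has a finite local minimum. Then $\mu$ has a density in $L^{1/(n-2+b)}(\R^n)$. It is concentrated on the interior of its support, where the density is of class $C^\infty$.
\end{corollary}

\subsection{On the description of the support beyond the threshold}
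For $\beta>1$ the boundary of the support may carry mass. If $\beta<2$, the dimension of that mass differs from $k-1$ by at most $\beta-1$.

\begin{theorem}\label{th-dim}
Let $1<\beta<2$. Then Theorem~{\rm\ref{th-main}(c)} remains valid. The measure $\mu|_{\partial S}$ is concentrated on a set of Hausdorff dimension at most $k-2+\beta$, and it vanishes on sets of dimension less than $k-\beta$.
\end{theorem}

The next result has no upper restriction on $\beta$. For open $M\subset\R^n$, the Hessian
\[
H(x):=\int\nabla_x^2\kappa(x,y)\,d\mu(y)+\nabla^2f(x)
\]
is given by an absolutely convergent integral at every $x\in M$ (Lemma~\ref{l-C11}).

\begin{theorem}\label{th-all}
Let $M\subset\R^n$ be open, $-1\le s<n-3$, and $p:=\lfloor s\rfloor+3$. Assume that $x_0\in S$ is nondegenerate in the sense that $\dim\ker H(x_0)=p$.\footnote{This is the smallest value that can occur on a set of positive $\mu$-measure; see Remark~\ref{r-null}.} Then, in a neighborhood of $x_0$, the set $S$ lies on a $p$-dimensional Lipschitz graph $\Gamma$, and $\mu$ is concentrated on the interior of $S$ relative to $\Gamma$. In particular, $S$ has Hausdorff dimension exactly $p$ there.
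\end{theorem}

\subsection{On the sharpness of the results}

\begin{example}[cf.\ \cite{CMSVW,CSW2}]
Corollary~\ref{cor-riesz} fails for every $\alpha\in(3,n)$. Let $\mu$ be the uniform probability measure on the unit sphere. Since $s+2<n-1$, its potential $U^\mu(x)=F(|x|^2)$ is bounded and of class $C^2$. Put
\[
f(x):=-F(1)-F'(1)(|x|^2-1)+L(|x|^2-1)^2 .
\]
For large $L$ the function $U^\mu+f$ is nonnegative, and it vanishes on the sphere. Thus (\ref{frost}) holds with $A=\R^n$.
\end{example}

\begin{example}
Corollary~\ref{cor-cap} fails for every $\alpha\in(4,n)$. Write $x=(x',x_n)$, and let $\mu$ be the uniform measure on $\Sigma:=\{|x'|=1,\ x_n=0\}$ with $U^\mu=1$ on $\Sigma$. Since $s+2<n-2$, we have $U^\mu\in C^2(\R^n)$. The function $U^\mu(x',0)$ is radial and has negative Laplacian on $\R^{n-1}$, so its radial derivative is negative for $x'\ne0$. As $U^\mu$ is even in $x_n$,
\[
U^\mu(x)\ge1+c(1-|x'|^2)-Cx_n^2\qquad(|x|\le1).
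\]
Hence, for small $\eps$, the capacitary measure of the ellipsoid $\{|x'|^2+x_n^2/\eps^2\le1\}$ is $\mu$, which lives on the equator.
\end{example}

The exponent of integrability is also the best possible.

\begin{theorem}\label{th-sharp}
Let $2<\alpha\le3$, $\alpha<n$, and let $A$ be the closed unit ball. There is a signed measure $\omega$ of finite energy with $U^\omega\in C_0^\infty(\R^n)$ such that $\hat\omega^A$ is compactly supported in the interior of $A$, its density belongs to no $L^q$ with $q>1/(\alpha-2)$, and its potential is not of class $C^2$.
\end{theorem}

\subsection{Remark}\label{sec-comp}
To our knowledge, the strongest general result in the range of Theorem~\ref{th-main} was the lower bound $s+2$ for the dimension \cite[Theorem~1]{BCLR}. The last assertion of Theorem~\ref{th-dim} is that bound, and it is included only for comparison. For radial fields and $s\ge n-3$, Chafa\"{\i}, Matzke, Saff, Vu and Womersley \cite[Theorem~1.1]{CMSVW} proved that the radii occurring in the support form a perfect set. Explicit densities are known for special radial fields; see \cite{BFMS,CSW1} and the references in \cite{CMSVW}. In one dimension, Carrillo and Shu \cite{CS} proved that supports of local minimizers have full dimension for kernels close to power laws. They also constructed less regular kernels with fractal behavior, which indicates that some condition on higher derivatives, as in $(\mathcal P_1)$, is needed.

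Conditions (\ref{frost}) form the obstacle problem for $(-\Delta)^{\alpha/2}$. Its solutions are of class $C^{1,1}$, by Frehse \cite{Fr} for $\alpha=4$ (see also \cite{CF}) and by Danielli, Haj Ali and Petrosyan \cite{DHP} for $2<\alpha<4$. For $\alpha\le3$, Theorem~\ref{th-main} says that the free boundary carries no reaction, and Theorem~\ref{th-sharp} shows that $C^{1,1}$ cannot be replaced by $C^2$.

For $\alpha>3$ we do not settle whether non-integer dimensions can occur at degenerate points. Theorems~\ref{th-dim} and~\ref{th-all} only restrict that possibility.

\section{Preliminary results}\label{sec-prel}

We give $M$ the induced Riemannian metric. The symbols $\nabla$, $\Delta$, $d(x,y)$, $B(x,r)$ and $dx$ refer to this metric, and derivatives of $\kappa$ are taken in $x$.

In local coordinates put $z:=x-y$, and let $|z|_x$ be the length of $z$ in the metric at $x$. The squared Euclidean distance between the corresponding points of $M$ is a smooth function of $(x,z)$, equal to $|z|_x^2+O(|z|^3)$. Only differentiation in $z$ increases the singularity of $\kappa$. We may assume $\delta\le1$, and then $(\mathcal P_1)$ gives
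\begin{equation}\label{ker}
\Delta\kappa=-\beta|z|_x^{\beta-k}+\mathcal R(x,z),\qquad|\partial_x^a\partial_z^b\mathcal R|\le C_{a,b}|z|^{\beta-k+\delta-|b|}.
\end{equation}
Note that $\beta-k=-s-2<0$. Applying $\Delta$ once more,
\[
\Delta^2\kappa=-\beta(2-\beta)(k-\beta)|z|_x^{\beta-k-2}+O\bigl(|z|^{\beta-k-2+\delta}\bigr).
\]
Hence, for $x$ in a compact subset of $M$ and all $y\in M\setminus\{x\}$,
\begin{align}
|\nabla^2\kappa|&\le C|x-y|^{-s-2},\qquad \Delta\kappa\le C-c|x-y|^{-s-2},\label{ker2}\\
\Delta^2\kappa&\le C-c|x-y|^{-s-4}\qquad\text{if $\beta<2$}.\label{ker4}
\end{align}
Since $s+2<k$, the function $\kappa(\cdot,y)$ belongs to the Sobolev class $W^{2,1}_{\rm loc}(M)$, so (\ref{ker2}) also holds in the sense of distributions. Put
\[
\Theta(x):=\int|x-y|^{-s-2}\,d\mu(y).
\]
The next lemma is essentially known, cf.\ \cite{BCLR,DHP}. We prove it in the form required here.

\begin{lemma}\label{l-C11}
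The function $\Theta$ is locally bounded on $M$. Moreover, $v\in C^{1,1}_{\rm loc}(M)$, $v\ge0$ on $M$, and $v=0$ on $S$.
\end{lemma}

\begin{proof}
On a small ball choose a smooth $\psi$ with $\Delta\psi\ge1$. By (\ref{ker2}), the functions $\kappa(\cdot,y)-C\psi$ are superharmonic there, and hence so is $v-C\psi$, with another $C$. Thus $v$ is lower semicontinuous and equals its essential lower limit at every point. Now $(\mathcal P_3)$ gives $v\ge0$ on $M$ and $v=0$ on $S$.

By (\ref{ker2}), $\Delta v\le C-c\Theta$ on the ball. Suppose that $c\Theta(x)>C$ at a point $x\in S$ of the ball. As $\Theta$ is lower semicontinuous, $v$ is then strictly superharmonic near $x$, where it attains its minimum. This is impossible, so $\Theta$ is locally bounded on $S$.

If $x$ is close to a given point of $S$ and $x^*$ is a point of $S$ nearest to $x$, then $|x^*-y|\le2|x-y|$ for all $y\in S$. As in \cite[Theorem~1.5]{L}, this gives
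\begin{equation}\label{near}
\Theta(x)\le2^{s+2}\Theta(x^*).
\end{equation}
Hence $\Theta$ is locally bounded on $M$, and by (\ref{ker2}) so is the distributional Hessian of $v$.
\end{proof}

$\bullet$ From now on we fix $x_0\in M$ and write $B_t:=B(x_0,tR)$. Here $R\in(0,1/4]$ is so small that $B_6$ is relatively compact in $M$, and the injectivity radius exceeds $6R$ at each of its points.

\begin{lemma}\label{l-int}
Let $\beta<2$. Then assertion {\rm(c)} of Theorem~{\rm\ref{th-main}} holds, and the density $\rho$ of $\mu|_{S^\circ}$ satisfies
\begin{equation}\label{dens}
\rho(y)\le C+C\int_{B_4}v(x)\,d(x,y)^{-k-2-\beta}\,dx\qquad(y\in S^\circ\cap B_1).
\end{equation}
\end{lemma}

\begin{proof}
The potential of $\mu|_{M\setminus B_5}$ is smooth on $B_5$ and can be included in $f$. So we may regard $\mu$ as a compactly supported distribution in the chart $B_6$. Decrease $\delta$ so that $\beta+\delta<2$. Cutting off (\ref{ker}) to small $z$ and taking the Fourier transform in $z$, we see that
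\[
T\nu:=\int\Delta\kappa(\cdot,y)\,d\nu(y)
\]
is a pseudodifferential operator. For $|\xi|\ge1$ its symbol is a nonzero smooth multiple of $|\xi|_x^{-\beta}$ modulo $S^{-\beta-\delta}_{1,0}$. Thus $T$ is elliptic, and it has a properly supported parametrix $E$ of order $\beta$ \cite[Section~18.1]{Ho}. The operator $P:=E\Delta$ has order $2+\beta<4$.

Take $\chi\in C_0^\infty(B_4)$ with $0\le\chi\le1$ and $\chi=1$ on $B_3$. Then $T\mu=\Delta(\chi v-\chi f)$ on $B_3$, so by pseudolocality
\[
\mu-P(\chi v)+P(\chi f)\in C^\infty(B_3).
\]
The operator $P$ maps compactly supported $C^4$ functions to continuous ones, and smooth functions to smooth ones. Off the diagonal, its kernel is smooth and bounded by $Cd(x,y)^{-k-2-\beta}$. For these facts see \cite[Sections~VI.4, VI.5]{St}. Since $\chi v=0$ on $S^\circ$ and $x_0$ is arbitrary, the lemma follows.
\end{proof}

\section{On nonnegative solutions of a biharmonic inequality}\label{sec-key}

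In this section $0<\beta<2$, and we use only the following two properties of a function $v$ and a finite positive measure $\mu$ on $B_5$ with support $S$:
\begin{itemize}
\item[$(\mathcal A_1)$] $v\in C^{1,1}(B_5)$, $v\ge0$, and $v=0$ on $S$.
\item[$(\mathcal A_2)$] On $B_5\setminus S$, $v$ is of class $C^4$ and $\Delta^2v\le C_0-c_0g$, where $C_0,c_0>0$ and
\[
g(x):=\int_{B_5}d(x,y)^{\beta-k-2}\,d\mu(y).
\]
\end{itemize}
They follow from $(\mathcal P_1)$--$(\mathcal P_3)$ by Lemma~\ref{l-C11} and (\ref{ker4}). Put
\[
u:=\sqrt{2v},\qquad\Omega:=\{v>0\},\qquad\sigma:=\Delta u\ \text{ on $\Omega$}.
\]

Let $x\in B_4$. Taylor's formula along the geodesic issuing from $x$ in the direction $-\nabla v(x)$ gives $0\le v(x)-t|\nabla v(x)|+Ct^2/2$ for $0\le t\le R$. Enlarge $C$ so that $|\nabla v|\le CR$, and take $t=|\nabla v(x)|/C$. This yields
\begin{equation}\label{glaeser}
|\nabla v|^2\le2Cv\quad\text{on $B_4$},
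\end{equation}
so $u$ is Lipschitz on $B_4$. The Lipschitz field $\nabla v$ vanishes off $\Omega$, whence $\Delta v=0$ a.e.\ off $\Omega$.

We also fix a smooth convex function $\Phi$ with $\Phi=0$ on $(-\infty,1]$ and $\Phi'=1$ on $[2,\infty)$, and we write $\Phi_\eps(t):=\eps\Phi(t/\eps)$.

\subsection{A substitute for the maximum principle}
For positive entire solutions of $\Delta^2v=-v^{-q}$, inequalities of the type $\Delta v\ge|\nabla v|^2/(2v)$ were proved by Ng\^o, Nguyen and Phan \cite{NNP}; see also \cite{FWX}. We need a local inequality of this kind, valid across an arbitrary zero set.

\begin{lemma}\label{l-sub}
There is $C_1>0$ such that the distribution $\tau:=\Delta u+C_1$ is a positive Radon measure on $B_3$. In particular, $\sigma\ge-C_1$ on $\Omega\cap B_3$, and $\sigma$ is integrable over $\Omega\cap K$ for every compact $K\subset B_3$.
\end{lemma}

\begin{proof}
On $\Omega$ we have
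\begin{equation}\label{lap}
\Delta v=|\nabla u|^2+u\sigma .
\end{equation}
Let $\mathcal L\varphi:=u\Delta\varphi+4\nabla u\cdot\nabla\varphi$. By Bochner's formula,
\[
\Delta^2v=\mathcal L\sigma+\sigma^2+2|\nabla^2u|^2+2\operatorname{Ric}(\nabla u,\nabla u).
\]
Since $|\nabla^2u|^2\ge\sigma^2/k$ and $\nabla u$ is bounded, $(\mathcal A_2)$ gives
\begin{equation}\label{Ls}
\mathcal L\sigma\le C-(1+2/k)\sigma^2\quad\text{on $\Omega\cap B_4$}.
\end{equation}
Put $a:=1+1/k$ and $\zeta:=16R^2-d(\cdot,x_0)^2$, so that $0<\zeta\le1$ on $B_4$. Then
\begin{equation}\label{Lb}
\mathcal Lu^{-a}=-au^{-a}\sigma+a(a-3)u^{-a-1}|\nabla u|^2\le-au^{-a}\sigma,\qquad\mathcal L\zeta^{-2}\le C\zeta^{-4}.
\end{equation}
For $\eps,L>0$ consider
\[
\Psi:=\sigma+\eps u^{-a}+L\zeta^{-2}\quad\text{on $\Omega\cap B_4$}.
\]
By (\ref{lap}), $\sigma\ge-C/u$. As $a>1$, the function $\Psi$ tends to $+\infty$ at the whole boundary of $\Omega\cap B_4$.

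Suppose that $\Psi$ takes negative values. It then has an interior minimum point, at which $-\sigma>\eps u^{-a}$ and $-\sigma>L\zeta^{-2}$. At this point (\ref{Ls}) and (\ref{Lb}) give
\[
0\le\mathcal L\Psi\le C-(1+2/k)\sigma^2+a\sigma^2+CL\zeta^{-4}\le\bigl(C+CL-L^2/k\bigr)\zeta^{-4}.
\]
This is false if $L$ is large, independently of $\eps$. For such $L$ we thus have $\Psi\ge0$, and letting $\eps\to0$ gives $\sigma\ge-C_1$ on $\Omega\cap B_3$.

The functions $u_\eps:=\Phi_\eps(u)$ vanish near $\{v=0\}$. They are of class $C^4$ and satisfy
\begin{equation}\label{ueps}
0\le u_\eps\le u,\qquad|\nabla u_\eps|\le C,\qquad\Delta u_\eps\ge-C_1\quad\text{on $B_3$}.
\end{equation}
Since $u_\eps\to u$ uniformly, $\tau\ge0$. Finally, $\tau$ has the density $\sigma+C_1$ on $\Omega\cap B_3$.
\end{proof}

By the local maximum principle for subsolutions \cite[Theorem~8.17]{GT}, applied to $u$ with the exponent $2$, Lemma~\ref{l-sub} implies
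\begin{equation}\label{mean}
v(x)\le Cr^{-k}\int_{B(x,r)}v+Cr^4\qquad\text{whenever $B(x,r)\subset B_3$}.
\end{equation}

\subsection{An integral estimate}
Define $w:=\Delta v+(C_1+1)u$ on $\Omega\cap B_3$. By (\ref{lap}), Lemma~\ref{l-sub} and $(\mathcal A_2)$,
\begin{equation}\label{w}
u\le w\le C,\qquad\Delta w\le C(1+|\sigma|)-c_0g .
\end{equation}

\begin{lemma}\label{l-green}
For every $m\in(0,1)$, $\displaystyle\int_{\Omega\cap B_2}u\,w^{m-1}g\,dx<\infty$.
\end{lemma}

\begin{proof}
Take $\eta\in C_0^\infty(B_3)$ with $\eta\ge0$ and $\eta=1$ on $B_2$. The function $\eta u_\eps$ has compact support in $\Omega$, and $\Delta(\eta u_\eps)\ge-C$ by (\ref{ueps}). Since $t^m$ is concave,
\[
-C\le\int_{\Omega\cap B_3}w^m\Delta(\eta u_\eps)=\int_{\Omega\cap B_3}\eta u_\eps\Delta(w^m)\le m\int_{\Omega\cap B_3}\eta u_\eps w^{m-1}\Delta w .
\]
By (\ref{w}) we have $u_\eps w^{m-1}\le u^m\le C$, and therefore
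\[
c_0\int_{\Omega\cap B_3}\eta u_\eps w^{m-1}g\le\frac Cm+C\int_{\Omega\cap B_3}\eta\,(1+|\sigma|).
\]
The right-hand side is finite by Lemma~\ref{l-sub} and does not depend on $\eps$. Apply Fatou's lemma.
\end{proof}

\subsection{Counting the scales}
For $y\in S\cap B_1$ and $j=0,1,\dots$ put
\[
r_j:=4^{-j}R,\qquad N_j(y):=\sup_{B(y,r_j)}u,\qquad b_j(y):=N_j(y)/r_j^2 .
\]
Let $\Lambda\ge1$ be a large constant, to be fixed in the next proof, and let
\[
\mathcal G(y):=\bigl\{j\ge1:\ b_j(y)\ge\max\{\Lambda,\,b_{j-1}(y)\}\bigr\}.
\]
If $\mathcal G(y)$ is finite, denote by $j(y)$ its largest element, with $j(y):=0$ if it is empty. By induction,
\begin{equation}\label{after}
b_j(y)\le\max\{\Lambda,\,b_{j(y)}(y)\}\quad\text{for all $j\ge j(y)$}.
\end{equation}

\begin{lemma}\label{l-count}
For every $m\in(0,1)$,
\[
\int_{B_1}\ \sum_{j\in\mathcal G(y)}r_j^{\beta-1}\Bigl(\frac{N_j(y)}{r_j}\Bigr)^{2m-1}d\mu(y)<\infty .
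\]
\end{lemma}

\begin{proof}
Let $j\in\mathcal G(y)$, $r:=r_j$ and $N:=N_j(y)$. Then $N\ge\Lambda r^2$, and $u\le16N$ on $B(y,4r)\subset B_2$. Apply (\ref{mean}) at the points of $B(y,r)$, and fix $\Lambda$ so large that the term $Cr^4$ is at most $N^2/4$. We get $\int_{B(y,2r)}v\ge cr^kN^2$. In view of the upper bound for $u$, this shows that
\begin{equation}\label{big}
u\ge cN\ \text{ on a subset of $B(y,2r)$ of volume at least $cr^k$}.
\end{equation}
Next take $\eta\in C_0^\infty(B(y,4r))$ with $0\le\eta\le1$, $\eta=1$ on $B(y,2r)$, and $|\Delta\eta|\le Cr^{-2}$. Since $w>0$, and $\Delta v=0$ a.e.\ off $\Omega$,
\[
\int_{\Omega\cap B(y,2r)}w\le\int v\Delta\eta+C\int\eta u\le Cr^{k-2}N^2+Cr^kN\le Cr^{k-2}N^2 .
\]
By Chebyshev's inequality, $w\le C(N/r)^2$ on at least half of the set in (\ref{big}). Hence
\[
\int_{\Omega\cap B(y,2r)}u\,w^{m-1}\ge c\,r^{k+1}(N/r)^{2m-1}.
\]
Multiply by $r^{\beta-k-2}$ and sum over $j\in\mathcal G(y)$. The sum of $r_j^{\beta-k-2}$ over those $j$ for which $2r_j>d(x,y)$ is at most $Cd(x,y)^{\beta-k-2}$. Therefore
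\[
\sum_{j\in\mathcal G(y)}r_j^{\beta-1}\Bigl(\frac{N_j(y)}{r_j}\Bigr)^{2m-1}\le C\int_{\Omega\cap B_2}u(x)\,w(x)^{m-1}d(x,y)^{\beta-k-2}\,dx .
\]
It remains to integrate with respect to $\mu$ and to use Lemma~\ref{l-green}.
\end{proof}

\subsection{Interior points of the support}
The next proof uses the energy method for dead cores, cf.\ Bernis \cite{Be}.

\begin{lemma}\label{l-core}
For $\mu$-almost every $y\in B_1$ the following holds: if $\mathcal G(y)$ is finite, then $y\in S^\circ$.
\end{lemma}

\begin{proof}
By the differentiation theorem for measures, $\liminf_{r\to0}r^{-k}\mu(B(y,r))>0$ for $\mu$-almost every $y$. Since $\beta<2$, we have $g(y)=\infty$ at such a point. Fix one, and assume that $\mathcal G(y)$ is finite. By (\ref{after}),
\begin{equation}\label{quartic}
\sup_{B(y,r)}v=O(r^4)\quad\text{as $r\to0$}.
\end{equation}
The function $g$ is lower semicontinuous. Given $G>0$, we can therefore choose $r\in(0,R)$ so that
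\begin{equation}\label{G}
\Delta^2v\le-G\quad\text{on $B(y,r)\setminus S$}.
\end{equation}

\emph{Step 1.} Let $B(x,2h)\subset B(y,r)$. Take $\eta\in C_0^\infty(B(x,2h))$ with $0\le\eta\le1$, $\eta=1$ on $B(x,h)$, and $|\nabla^i\eta|\le Ch^{-i}$ for $i=1,2$. Multiply (\ref{G}) by $\eta^4\Phi_\eps(v)$, which has compact support in $\Omega$, and integrate by parts twice. By (\ref{glaeser}), the functions $\Delta\Phi_\eps(v)$ are uniformly bounded, and they tend to $\Delta v$ a.e. Letting $\eps\to0$, we obtain
\[
G\int\eta^4v\le-\int\Delta(\eta^4v)\,\Delta v\le-\frac12\int\eta^4(\Delta v)^2+\frac C{h^2}\int\eta^2|\nabla v|^2+\frac C{h^4}\int_{B(x,2h)}v^2 .
\]
Moreover, $\int\eta^2|\nabla v|^2=-\int\eta^2v\Delta v+\frac12\int v^2\Delta(\eta^2)$. By Young's inequality, it follows that
\[
G\int_{B(x,h)}v\le Ch^{-4}\int_{B(x,2h)}v^2 .
\]
Combined with (\ref{mean}), this gives
\begin{equation}\label{iter}
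v(x)\le C_2\Bigl(G^{-1}h^{-4}\sup_{B(x,2h)}v^2+h^4\Bigr),
\end{equation}
where $C_2$ does not depend on $G$, $r$, $x$ or $h$.

\emph{Step 2.} For $i\ge0$ put
\[
t_i:=(1+2^{-i})r/2,\qquad h_i:=2^{-i}r/8,\qquad a_i:=h_i^{-4}\sup_{B(y,t_i)}v .
\]
Since $t_i-t_{i+1}=2h_i$, (\ref{iter}) yields $a_{i+1}\le16C_2(a_i^2/G+1)$. By (\ref{quartic}), $a_0\le D$ for some $D\ge32C_2$ independent of $r$. Take $G:=32C_2D$ and the corresponding $r$. Then $a_i\le D$ for all $i$, by induction, and so $v=0$ on $B(y,r/2)$. In view of (\ref{G}), the open set $B(y,r/2)\setminus S$ must be empty.
\end{proof}

\begin{corollary}\label{c-key}
If $\beta\le1$, then $\mathcal G(y)$ is finite for $\mu$-almost every $y\in B_1$, and
\[
\mu(B_1\cap\partial S)=0,\qquad\int_{B_1}r_{j(y)}^{\beta-1}\,d\mu(y)<\infty .
\]
\end{corollary}

\begin{proof}
Take $m=1/2$ in Lemma~\ref{l-count}. The terms of the sum become $r_j^{\beta-1}\ge1$. Hence $\mathcal G(y)$ is finite $\mu$-a.e., and the stated integral converges. Lemma~\ref{l-core} now shows that $\mu(B_1\cap\partial S)=0$.
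\end{proof}

\section{Proofs of Theorems~\ref{th-main}, \ref{th-dim} and Corollaries~\ref{cor-riesz}--\ref{cor-int}}

\subsection{Proof of Theorem~\ref{th-main}}
Countably many balls of the form $B_1$ cover $M$, so (a) follows from Corollary~\ref{c-key}. Assertion (c) is contained in Lemma~\ref{l-int}. By (a) and (c), $\mu$ is absolutely continuous, with a density $\rho$ vanishing off $S^\circ$.

Let $y\in S^\circ\cap B_1$. Then $N_j(y)=0$ for large $j$, so $\mathcal G(y)$ is finite; put $r_*:=r_{j(y)}$. Since $u$ is Lipschitz and $u(y)=0$, we have $N_j\le Cr_j$ for all $j$. By (\ref{after}), also $N_j\le Cr_j^2/r_*$ for $j\ge j(y)$. Now (\ref{dens}) gives
\[
\rho(y)\le C+C\sum_{j\ge0}N_j^2r_j^{-2-\beta}\le C+C\sum_{j\le j(y)}r_j^{-\beta}+Cr_*^{-2}\sum_{j>j(y)}r_j^{2-\beta}\le Cr_*^{-\beta}.
\]
Hence, by Corollary~\ref{c-key},
\[
\int_{B_1}\rho^{1/\beta}\,dx=\int_{B_1}\rho^{(1-\beta)/\beta}\,d\mu\le C\int_{B_1}r_{j(y)}^{\beta-1}\,d\mu(y)<\infty ,
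\]
which proves (b).\qed

\subsection{Proof of Theorem~\ref{th-dim}}
Assertion (c) is again Lemma~\ref{l-int}. By Lemma~\ref{l-C11}, $\mu(B(x,r))\le Cr^{k-\beta}$ locally, so $\mu$ vanishes on sets of dimension less than $k-\beta$.

Let $Y$ be the set of those $y\in B_1\cap\partial S$ for which $\mathcal G(y)$ is infinite and the sum in Lemma~\ref{l-count} is finite for every rational $m\in(0,1/2)$. By Lemmas~\ref{l-count} and~\ref{l-core}, $Y$ carries $\mu|_{B_1\cap\partial S}$. For $y\in Y$ the terms of each such sum tend to zero, so
\[
N_j(y)\ge r_j^{1+(\beta-1)/(1-2m)}\quad\text{for all large $j\in\mathcal G(y)$}.
\]
Fix $t\in(\beta,2)$. Taking $m$ small, we get
\begin{equation}\label{slow}
\limsup_{r\to0}\ r^{-t}\sup_{B(y,r)}u=\infty\qquad(y\in Y).
\end{equation}

Suppose that $\tau(B(y,r))=O(r^{k-2+t})$ for some $y\in Y$. For small $r$, let $h\ge0$ be the harmonic function on $B(y,2r)$ with boundary values $u$. Then $h-u$ is the Green potential of $\tau-C_1\,dx$ in this ball. Since $u(y)=0$, the usual upper bound for the Green function yields
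\[
u\le h+Cr^2,\qquad h(y)\le C\int_0^{4r}\tau(B(y,\varrho))\,\varrho^{1-k}\,d\varrho=O(r^t).
\]
By Harnack's inequality, $\sup_{B(y,r)}u=O(r^t)$, contrary to (\ref{slow}).

Thus the Radon measure $\tau$ has infinite upper $(k-2+t)$-dimensional density at every point of $Y$. Hence $\mathcal H^{k-2+t}(Y)=0$, by \cite[Theorem~6.9]{Ma}. Letting $t\downarrow\beta$ completes the proof.\qed

\subsection{Proofs of the corollaries}
For Corollary~\ref{cor-riesz}, let $M$ be an open ball with $\overline M\subset D$. The potential of $\mu|_{\R^n\setminus M}$ is smooth on $M$; we add it to $f-\ell$. Borel sets of inner capacity zero are Lebesgue null. After division by $s=n-\alpha$, conditions (\ref{frost}) therefore give $(\mathcal P_3)$ for $\mu|_M$, and Theorem~\ref{th-main} applies with $\beta=\alpha-2$.

In Corollary~\ref{cor-cap}, the potential of $\gamma_A$ is strictly superharmonic. It is at least $1$ throughout the interior of $A$, hence greater than $1$ there, and so $S(\gamma_A)\subset\partial A$. Since $s<n-1$, surface measure on $\partial A$ has finite energy, so it vanishes on Borel sets of inner capacity zero. Theorem~\ref{th-main} thus applies with $M=\partial A$, $\beta=\alpha-3$ and constant $f$.

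In Corollary~\ref{cor-int}, $(\mathcal P_1)$ holds with $s=-b$ and $\delta=a-b$. We vary $\mu$ as in \cite{BCLR}. Let $M$ be a sufficiently small open ball with $\mu(M)>0$. Let $\nu_1$ and $\nu_2$ be normalized restrictions of $\mu$ and of Lebesgue measure, respectively, to Borel subsets of $M$. For small $t>0$, the probability measure $\mu+t(\nu_2-\nu_1)$ lies within $\infty$-Wasserstein distance $\operatorname{diam}M$ of $\mu$. Differentiating its energy at $t=0$ gives $\int V\,d\nu_2\ge\int V\,d\nu_1$, where $V:=\int\kappa(\cdot,y)\,d\mu(y)$. Hence, for some $\ell\in\R$, we have $V\ge\ell$ a.e.\ on $M$ and $V\le\ell$ $\mu$-a.e.\ on $M$. So $\mu|_M$ satisfies $(\mathcal P_3)$ with a smooth $f$. Apply Theorem~\ref{th-main} with $\beta=n-2+b$, and cover the support by finitely many such balls.\qed

\section{Proof of Theorem~\ref{th-all}}

Let $x_0=0$, $\Pi:=\ker H(0)$, and $\beta':=p-2-s\in(0,1]$. We shall reduce the problem to Section~\ref{sec-key} by minimizing $v$ in the directions orthogonal to $\Pi$.

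\emph{Step 1: $H\ge0$ on $S$.} For $y\ne x$, the mean of $|\nabla^2\kappa(z,y)-\nabla^2\kappa(x,y)|$ over $z\in B(x,r)$ is at most $C|x-y|^{-s-2}$, and it tends to $0$ with $r$. Since $\Theta(x)<\infty$, every $x\in M$ is a Lebesgue point of $H$, the distributional Hessian of $v$. For $x\in S$ we have $v(x)=0$ and $\nabla v(x)=0$. The functions $r^{-2}v(x+r\,\cdot)$ are locally bounded in $C^{1,1}$, and therefore
\begin{equation}\label{taylor}
r^{-2}v(x+rz)\to\tfrac12H(x)z\cdot z\quad\text{locally uniformly as $r\to0$}.
\end{equation}
As $v\ge0$, the claim follows.

\emph{Step 2: $H$ is continuous at $0$.} For small $r$, let $H_r$ and $\Theta_r$ be the contributions of $\mu|_{B(0,r)}$ to $H$ and $\Theta$. Then $|H_r|\le C\Theta_r$, and $H-H_r$ is continuous near $0$. By $(\mathcal P_1)$, the trace of $\nabla^2\kappa$ on $\Pi$ is at most $-\frac12\beta'|x-y|^{-s-2}$ when $|x-y|$ is small. For $x\in S$ near $0$, Step~1 thus gives
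\[
\tfrac12\beta'\,\Theta_r(x)\le\operatorname{tr}_\Pi(H-H_r)(x).
\]
As $x\to0$, the right-hand side tends to $-\operatorname{tr}_\Pi H_r(0)\le C\Theta_r(0)$. Inequality (\ref{near}) also holds for $\Theta_r$, so the upper limit of $\Theta_r(x)$ as $x\to0$ in $M$ is at most $C\Theta_r(0)$. Hence
\[
\limsup_{x\to0}|H(x)-H(0)|\le C\Theta_r(0),
\]
and the right-hand side tends to $0$ with $r$.

\emph{Step 3: the graph.} Write $x=(x',x'')\in\Pi\times\Pi^\perp$. The form $H(0)$ is positive definite on $\Pi^\perp$. Given a small $\eps>0$, choose $r<\eps$ so that $|H-H(0)|\le\eps$ on the closure of $Q:=\{|x'|<r,\ |x''|<r\}$. Then $v(x',\cdot)$ is uniformly convex, $v(x',0)\le\eps r^2$, and $v(x',x'')\ge cr^2$ for $|x''|=r$. So $v(x',\cdot)$ has a unique minimum point $\gamma(x')$, which is interior.

At this point the gradient of $v$ in $x''$ vanishes. Comparing this equation at two points shows that $\gamma$ is Lipschitz with constant $C\eps$. The graph $\Gamma$ of $\gamma$ contains $S\cap Q$, because $v\ge0$ and $v=0$ on $S$. Put
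\[
\tilde v(x'):=v(x',\gamma(x')),
\]
and let $\tilde\mu$ and $\tilde S$ be the projections of $\mu|_Q$ and $S\cap Q$ to $\Pi$. Then $\tilde S$ is the support of $\tilde\mu$ in $\{|x'|<r\}$. The gradient $\nabla\tilde v=(\nabla_{x'}v)(x',\gamma(x'))$ is Lipschitz, so $\tilde v$ and $\tilde\mu$ satisfy $(\mathcal A_1)$.

\emph{Step 4: the differential inequality.} Off $\tilde S$, the implicit function theorem gives $\gamma\in C^3$, and hence $\tilde v\in C^4$. Let $T_i:=(e_i,\partial_i\gamma)$ and $\gamma_{ij}:=\partial_i\partial_j\gamma\in\Pi^\perp$, where $(e_i)$ is an orthonormal basis of $\Pi$. For $e\in\Pi^\perp$, differentiating the identity $\nabla v\cdot e=0$ along $\Gamma$ gives
\[
\nabla^2v(T_i,e)=0,\qquad\nabla^3v(T_i,T_j,e)=-\nabla^2v(\gamma_{ij},e).
\]
It follows that $\partial_i\partial_j\partial_l\tilde v=\nabla^3v(T_i,T_j,T_l)$. Differentiating once more,
\[
\Delta^2\tilde v=\sum_{i,j}\nabla^4v(T_i,T_i,T_j,T_j)-\nabla^2v(\Delta\gamma,\Delta\gamma)-2\sum_{i,j}\nabla^2v(\gamma_{ij},\gamma_{ij}).
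\]
The two subtracted terms are nonnegative, by convexity in $x''$.

For $x,y\in\Gamma$ we have $|x''-y''|\le C\eps|x'-y'|$, while $|T_i-e_i|\le C\eps$. By $(\mathcal P_1)$ and homogeneity, the sum $\sum_{i,j}\nabla^4\kappa(x,y)(T_i,T_i,T_j,T_j)$ therefore equals
\[
\bigl(-\beta'(2-\beta')(p-\beta')+O(\eps+r^\delta)\bigr)\,|x'-y'|^{\beta'-p-2}.
\]
The coefficient is at most $-c$ if $\eps$ is small. The contributions of $f$ and of $\mu|_{M\setminus Q}$ are bounded on the part of $\Gamma$ where $|x'|<r/2$. Thus $(\mathcal A_2)$ holds on this ball of $\Pi$, with $p$ and $\beta'$ in place of $k$ and $\beta$. By Corollary~\ref{c-key}, $\tilde\mu$ is concentrated near $0$ on the interior of $\tilde S$, and the theorem follows.\qed

\begin{remark}\label{r-null}
By (\ref{taylor}), the set $S$ is tangent to $\ker H(x)$ at each of its points $x$. The points where $\dim\ker H<p$ thus form a countably $(p-1)$-rectifiable set, cf.\ \cite[Lemma~15.13]{Ma}. Such a set is $\mu$-null, because $\Theta$ is locally bounded and $s+2\ge p-1$; see \cite[Theorem~8.7]{Ma}.
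\end{remark}

\section{Proof of Theorem~\ref{th-sharp}}\label{sec-sharp}

We glue together equilibrium measures supported by very flat ellipsoids.

\emph{Step 1: the potential of an ellipsoid.} Write $x=(x',x_n)$. For $0<\eps<r<1/2$ and $t\ge0$ put
\[
q_t(x):=\frac{|x'|^2}{r^2+t}+\frac{x_n^2}{\eps^2+t},\qquad d\pi(t):=\frac{t^{\alpha/2-1}\,dt}{(r^2+t)^{(n-1)/2}(\eps^2+t)^{1/2}} .
\]
We need the following classical type of formula, in which $c_1=c_1(n,\alpha,r,\eps)>0$:
\begin{equation}\label{ell}
\int|x-y|^{\alpha-n}\bigl(\theta-q_0(y)\bigr)_+^{1-\alpha/2}\,dy=c_1\int_0^\infty\bigl(\theta-q_t(x)\bigr)_+\,d\pi(t)\qquad(\theta>0).
\end{equation}
The integrand on the left is understood to vanish where $q_0\ge\theta$.

To verify (\ref{ell}), write $|x|^{\alpha-n}$ as a constant times $\int_0^\infty p_\varrho(x)\varrho^{\alpha/2-1}d\varrho$, where $p_\varrho$ is the heat kernel. Convolving Gaussians and substituting $t=4\lambda\varrho$, we find that the potential of $e^{-\lambda q_0}\,dx$ is a constant, independent of $\lambda>0$, times $\lambda^{-\alpha/2}\int e^{-\lambda q_t}\,d\pi(t)$. After multiplication by $\Gamma(2-\alpha/2)\lambda^{\alpha/2-2}$, this says that the two sides of (\ref{ell}) have the same Laplace transform in $\theta$. So they agree for almost every $(x,\theta)$ and, by homogeneity, for every $\theta$ and almost every $x$. The left-hand side is superharmonic in $x$ and the right-hand side is continuous, so they agree everywhere.

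\emph{Step 2: flattening.} Fix $r$ and let $\eps\to0$; constants may now depend on $r$. Since $2<\alpha<n$, the total mass of $\pi$ stays bounded. Since $\alpha\le3$, the quantity $Z:=\int(\eps^2+t)^{-1}d\pi(t)$ satisfies
\[
Z\to\infty,\qquad Z\le C\eps^{\alpha-3}\log(1/\eps).
\]
Let $\nu$ be the measure with density $(c_1Z)^{-1}(1-q_0)_+^{1-\alpha/2}$. By (\ref{ell}),
\begin{equation}\label{block}
U^\nu(x)+x_n^2+a|x'|^2-b=Z^{-1}\int\bigl(q_t(x)-1\bigr)_+\,d\pi(t),
\end{equation}
where $a:=Z^{-1}\int(r^2+t)^{-1}d\pi$ and $b:=Z^{-1}\int d\pi$ both tend to $0$. The right-hand side of (\ref{block}) is nonnegative, and it vanishes on $S(\nu)=\{q_0\le1\}$.

Formula (\ref{ell}) also gives $U^\nu\le b$, whence $\nu(\R^n)\to0$. Evaluating it at $x=2re_1$ gives $\nu(\R^n)\ge c/Z$. As $S(\nu)$ has volume $C\eps$, H\"older's inequality shows that the $L^q$ norm of the density of $\nu$ is at least
\begin{equation}\label{blow}
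cZ^{-1}\eps^{1/q-1}\ge\frac{c\,\eps^{1/q-(\alpha-2)}}{\log(1/\eps)},
\end{equation}
and this tends to infinity if $q>1/(\alpha-2)$.

\emph{Step 3: gluing.} For $j\ge1$ put $z_j:=2^{-j}e_1$ and $r_j:=2^{-j}/10$. The balls $B(z_j,2r_j)$ have disjoint closures and lie in $B(0,3/5)$. Choose $\chi_j\in C_0^\infty(B(z_j,2r_j))$ with $0\le\chi_j\le1$ and $\chi_j=1$ on $B(z_j,3r_j/2)$. Let $\nu_j$ and $v_j$ be the measure $\nu$ and the function (\ref{block}) for the parameters $r_j,\eps_j$, both translated by $z_j$. Put
\[
f_j:=\chi_j(v_j-x_n^2)-U^{\nu_j}=\chi_j\bigl(a_j|x'-z_j'|^2-b_j\bigr)-(1-\chi_j)U^{\nu_j}.
\]
This function is smooth. By Step~2, it tends to $0$ uniformly with all derivatives as $\eps_j\to0$. Choose $\eps_j$ so small that
\[
\|f_j\|_{C^j(\R^n)}+b_j+\nu_j(\R^n)\le2^{-j},
\]
and that the density of $\nu_j$ has norm at least $j$ in $L^{1/(\alpha-2)+1/j}$. The latter is possible by (\ref{blow}).

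Then $f:=x_n^2+\sum f_j$ is smooth. The measure $\mu:=\sum\nu_j$ is finite and has bounded potential, hence finite energy. The continuous function
\[
v:=U^\mu+f=\Bigl(1-\sum\chi_j\Bigr)x_n^2+\sum\chi_jv_j
\]
is nonnegative and vanishes on $S(\mu)$. The density of $\mu$ lies in no $L^q$ with $q>1/(\alpha-2)$. Furthermore, $\partial_n^2v$ equals $0$ at the points $z_j$ and $2$ at the points $\frac7{10}z_j$. So $v$, and hence $U^\mu$, is not of class $C^2$ near the origin.

Finally, take $\chi\in C_0^\infty(\R^n)$ with $\chi=1$ on $A$. The function $(-\Delta)^{\alpha/2}(\chi f)$ is bounded and integrable. A suitable multiple of it is therefore the density of a signed measure $\omega$ of finite energy with $U^\omega=-\chi f$. By Theorem~\ref{th-Z}, $\mu=\hat\omega^A$.\qed

\end{document}
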